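\documentclass[11pt, a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\load}{\mathrm{load}}

\title{\textbf{Optimal Hardness of Single-Source Unsplittable Flow \\ via One-Versus-All Labelings}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent In the single-source unsplittable flow problem, commodities with a common origin must each be routed along one path, with the objective of minimizing congestion. Under the standard assumption that no demand exceeds any capacity, the algorithm of Dinitz, Garg, and Goemans (1999) is a $2$-approximation. The factor $2$ is known to be tight against the fractional optimum. Whether another algorithm could do better against the unsplittable optimum has remained open, and hardness results approaching $2$ have required an additional budget on routing costs.

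\medskip \noindent We settle this question for directed networks by proving that, for every $\eps > 0$, congestion is NP-hard to approximate within factor $2-\eps$. This holds in acyclic networks with uniform capacities, two demand values, and no costs. Our reduction also yields two finer thresholds. First, when demands are integers of size at most $D$ and capacities are at least $U \geq D$, the best polynomial-time ratio is exactly $1 + \frac{D-1}{U}$, unless $\mathrm{P} = \mathrm{NP}$. Second, when every commodity may use $k$ paths and demands are at most a $\rho$-fraction of the smallest capacity, the best ratio is exactly $1 + \frac{\rho}{k}$.
\end{abstract}

\thispagestyle{empty}
\newpage
\thispagestyle{empty}
\tableofcontents
\newpage
\setcounter{page}{1}

\section{Introduction}

The single-source unsplittable flow problem was introduced by \citet{Kleinberg96} as a common generalization of several routing, packing, and scheduling problems. A source serves a collection of demands over a capacitated network, and each demand has to travel along one path. Without the last requirement, this is a maximum flow computation. With it, even two parallel arcs suffice to express the partition problem. We refer the reader to the survey of \citet{Kolliopoulos07} for the history of this model and for its multi-source relatives.

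From a technical point of view, a common source makes the problem much more flexible than general unsplittable routing. Whenever two paths meet at a vertex, their commodities can exchange the prefixes that lead to it. Algorithms exploit such exchanges to repair overloaded arcs. For the same reason, hardness is difficult to prove, since a reduction has little control over which commodity uses which part of the network. This is especially so under the no-bottleneck assumption, where every arc is wide enough for every commodity.

\paragraph{Classical work.} \citet{Kleinberg96} gave the first constant-factor approximation for congestion under the no-bottleneck assumption, and \citet{KolliopoulosS01} improved the factor to $3$. \citet{DinitzGG99} proved that any fractional flow can be made unsplittable while increasing the load of each arc by less than the maximum demand. The resulting $2$-approximation has not been improved since.

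\paragraph{Recent advances.} Later research has mostly tried to add further guarantees to this rounding theorem, such as lower bounds on arc loads \citep{MorellS22} and the preservation of routing costs \citep{Skutella02, TraubVZ24, SwamyTVZ25}. Goemans' conjecture, that costs can be preserved with the same additive error, was refuted by Rybin in 2026; see the account of \citet{GeXLL26}. The theorem has also been extended to transshipments \citep{DebguptaMS26}.

\paragraph{Is the factor $2$ necessary?} All of these results compare an unsplittable flow with a fractional one. Against that benchmark, $2$ is best possible \citep{DinitzGG99}. However, an integrality gap rules out only one relaxation, and in an important special case a stronger relaxation is known to break the barrier of $2$. The question studied here is whether any polynomial-time algorithm can do so in general.

\subsection{Model formulation} \label{subsec:model}

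\paragraph{Networks and flows.} An instance consists of a directed graph $G = (V,A)$ with a capacity $c_a > 0$ for each arc $a \in A$, a source $s \in V$, and $n$ commodities. Commodity $i \in [n]$ has a demand $d_i > 0$ and a terminal $t_i \in V$ that is reachable from $s$. Several commodities may share a terminal. A \emph{fractional flow} distributes each demand $d_i$ over simple $s$-$t_i$ paths. The flow is \emph{$k$-splittable} when every commodity uses at most $k$ paths, and \emph{unsplittable} when every commodity uses one path. We write $\load_f(a)$ for the total amount that a flow $f$ sends through the arc $a$.

\paragraph{The congestion objective.} The congestion of $f$ is the smallest factor $\gamma \geq 1$ such that $\load_f(a) \leq \gamma c_a$ for every $a \in A$. We wish to compute an unsplittable flow of minimum congestion, or more generally, a $k$-splittable one. The convention $\gamma \geq 1$ plays no role in our hardness proofs.

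\paragraph{The no-bottleneck assumption.} Let $d_{\max} = \max_{i \in [n]} d_i$ and $c_{\min} = \min_{a \in A} c_a$. The no-bottleneck assumption states that $d_{\max} \leq c_{\min}$. Every instance considered in this paper satisfies it.

\subsection{Known approximability results} \label{subsec:known}

\paragraph{The rounding theorem.} All upper bounds in this paper are short consequences of the following result.

\begin{theorem}[\citealp{DinitzGG99}] \label{thm:DGG}
Given a fractional flow $f$, one can compute in polynomial time an unsplittable flow $g$ such that $\load_g(a) < \load_f(a) + d_{\max}$ for every $a \in A$.
\end{theorem}

\paragraph{Restricted assignment.} Suppose that $s$ has one arc to each of several machines, and that each machine has arcs to the jobs it may process. With uniform capacities, this is makespan minimization under restricted assignment, for which \citet{LenstraST90} gave a $2$-approximation. Here too, the fractional relaxation has an integrality gap of $2$. Nevertheless, \citet{Svensson12} showed that the optimum can be estimated in polynomial time within factor $\frac{33}{17} + \eps$, and \citet{JansenR17} improved this factor to $\frac{11}{6} + \eps$. It was therefore conceivable that similar methods would apply to arbitrary networks.

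\paragraph{Hardness results.} Through restricted assignment, a reduction of \citet{LenstraST90} rules out ratios below $\frac{3}{2}$. This bound is attained when the only demand values are $\frac{1}{2}$ and $1$ \citep{KolliopoulosS01}. The strongest previously published bound for congestion that we know of, with or without the no-bottleneck assumption, is $\frac{1+\sqrt{5}}{2} \approx 1.618$, due to \citet{Skutella02}. The result closest to ours is that of \citet{ErlebachH04}, who ruled out a factor of $2-\eps$ when arcs have costs and the flow must in addition respect a cost budget exactly. For the objective of maximizing the routed demand, \citet{ShepherdV17} obtained polynomial lower bounds on instances that violate the no-bottleneck assumption.

\subsection{Main contributions}

Our main contribution is to show that the approximation ratio of \citet{DinitzGG99} is optimal for directed networks, unless $\mathrm{P} = \mathrm{NP}$.

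\begin{theorem} \label{thm:main}
For every fixed $\eps > 0$, it is NP-hard to approximate the minimum congestion of a single-source unsplittable flow within factor $2 - \eps$. This holds even in acyclic networks with two demand values, where every capacity is equal to $d_{\max}$.
\end{theorem}

\paragraph{One-versus-all labelings.} In Section~\ref{sec:labeling}, we isolate the source of hardness. Variables receive labels, and each clause is a set of $r$ variable-label pairs. It is NP-hard to distinguish instances where some labeling picks at most one pair from every clause from those where every labeling picks all pairs of some clause. This follows from label cover by a standard collision argument.

\paragraph{From labelings to flows.} Section~\ref{sec:reduction} contains the new construction. Each variable becomes a heavy commodity, which selects its label by choosing one of several long paths. Along the way, it competes with the light commodities of every clause that mentions this label. Light commodities must be able to join these paths midway, whereas heavy ones must not. We separate the two by admitting light flow through many arcs, each of which is almost filled by demands that have no other route. For all integers $2 \leq D \leq U$, the construction creates a gap between maximum loads $U$ and $U + D - 1$, using the demands $1$ and $D$.

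\paragraph{Exact thresholds.} In Section~\ref{sec:thresholds}, we derive Theorem~\ref{thm:main} and compare our gap with Theorem~\ref{thm:DGG}. For integer demands of size at most $D$ and capacities of at least $U$, the two bounds coincide at $1 + \frac{D-1}{U}$. For $k$-splittable flows with $d_{\max} \leq \rho \cdot c_{\min}$, they show that the threshold is $1 + \frac{\rho}{k}$.

\section{One-Versus-All Labelings} \label{sec:labeling}

In this section, we define the labeling problem that our networks will encode, and we prove that it is NP-hard. The problem is a close relative of the promise satisfiability problems of \citet{AustrinGH17} and \citet{BrandtsWZ21}. Since our alphabet may be an arbitrarily large constant, their machinery is not needed. A short argument suffices, in the spirit of the multi-prover systems of \citet{Feige98}, in which all provers agree on yes-instances while hardly any two agree on no-instances.

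\subsection{Label cover: Preliminaries}

A label cover instance consists of a simple bipartite graph $(X,Y,E)$ without isolated vertices, two finite alphabets $\Sigma$ and $\Gamma$, and a map $\pi_{xy} : \Sigma \to \Gamma$ for every edge $(x,y) \in E$. A pair of labelings $\ell : X \to \Sigma$ and $\ell' : Y \to \Gamma$ satisfies the edge $(x,y)$ when $\pi_{xy}(\ell(x)) = \ell'(y)$. The \emph{value} of the instance is the maximum fraction of edges that can be satisfied simultaneously.

We use the following well-known consequence of the PCP theorem \citep{AroraS98, AroraLMSS98}. It is obtained by applying the parallel repetition theorem of \citet{Raz98} to the clause-variable game of the 3SAT-5 formulas of \citet{Feige98}.

\begin{theorem} \label{thm:LC}
For every $\delta \in (0,1)$, there is a constant $\Delta$ such that it is NP-hard to distinguish label cover instances of value $1$ from those of value at most $\delta$. This holds even when all vertices of $Y$ have the same degree, and when $|\Sigma|$, $|\Gamma|$, and all degrees are at most $\Delta$.
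\end{theorem}

\subsection{The labeling problem and its hardness}

\paragraph{Instances.} Fix an integer $r \geq 2$. An \emph{$r$-labeling instance} $(X, \Sigma, \mathcal{C})$ consists of a set $X$ of variables, an alphabet $\Sigma$, and a family $\mathcal{C}$ of clauses, each being an $r$-element subset of $X \times \Sigma$. A labeling $\ell : X \to \Sigma$ \emph{picks} the pair $(x,\sigma)$ when $\ell(x) = \sigma$. We call the instance
\begin{itemize}
    \item a \emph{yes-instance}, when some labeling picks at most one pair from every clause;
    \item a \emph{no-instance}, when every labeling picks all $r$ pairs of some clause.
\end{itemize}

\begin{lemma} \label{lem:labeling}
For every fixed $r \geq 2$, there is a constant $B$ such that it is NP-hard to distinguish yes-instances from no-instances, even when $|\Sigma| \leq B$ and every pair belongs to at most $B$ clauses.
\end{lemma}

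\paragraph{Creating the clauses.} Consider a label cover instance given by Theorem~\ref{thm:LC} with $\delta = \frac{1}{r^2}$. We keep $X$ as the set of variables and $\Sigma$ as the alphabet. For every $y \in Y$, every sequence $x_1, \ldots, x_r$ of neighbors of $y$, possibly with repetitions, and every sequence $\sigma_1, \ldots, \sigma_r \in \Sigma$ such that
\begin{equation} \label{eqn:distinct}
\pi_{x_1 y}(\sigma_1), \ldots, \pi_{x_r y}(\sigma_r) \quad \text{are pairwise distinct},
\end{equation}
we create the clause $\{ (x_1,\sigma_1), \ldots, (x_r,\sigma_r) \}$. By condition~\eqref{eqn:distinct}, its $r$ pairs are indeed distinct.

There are at most $|Y| \cdot \Delta^{2r}$ clauses, and they can be listed in polynomial time. A clause containing a given pair $(x,\sigma)$ is determined by a neighbor $y$ of $x$ and by $r-1$ further pairs whose variables are adjacent to $y$. Thus, every pair belongs to at most $B = \Delta^{2r-1}$ clauses, and $|\Sigma| \leq \Delta \leq B$.

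\paragraph{The gap.} Suppose that $\ell$ and $\ell'$ satisfy all edges, and consider a clause created for $y \in Y$. Whenever $\ell$ picks its pair $(x_j, \sigma_j)$, we have $\pi_{x_j y}(\sigma_j) = \ell'(y)$. By condition~\eqref{eqn:distinct}, this happens for at most one index $j$, and hence we have a yes-instance. The next claim, proved in Section~\ref{subsec:proof_collision}, handles the opposite case and completes the proof of Lemma~\ref{lem:labeling}.

\begin{claim} \label{clm:collision}
If the label cover instance has value at most $\frac{1}{r^2}$, then $(X, \Sigma, \mathcal{C})$ is a no-instance.
\end{claim}

\subsection{Proof of Claim~\ref{clm:collision}} \label{subsec:proof_collision}

Fix a labeling $\ell : X \to \Sigma$. For $y \in Y$ and $b \in \Gamma$, let $q_y(b)$ be the fraction of neighbors $x$ of $y$ for which $\pi_{xy}(\ell(x)) = b$. Let $\ell'(y)$ be a label that maximizes $q_y$. Since all vertices of $Y$ have the same degree, the fraction of edges satisfied by $\ell$ and $\ell'$ is
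\[ \frac{1}{|Y|} \sum_{y \in Y} \max_{b \in \Gamma} q_y(b) ~~\leq~~ \frac{1}{r^2} \ . \]

Now draw $y \in Y$ uniformly at random, and then draw $r$ independent uniform neighbors $x_1, \ldots, x_r$ of $y$. Recalling that $\sum_{b \in \Gamma} q_y(b) = 1$, for any two indices $i \neq j$ we have
\[ \Pr \left[ \pi_{x_i y}(\ell(x_i)) = \pi_{x_j y}(\ell(x_j)) \right] ~~=~~ \frac{1}{|Y|} \sum_{y \in Y} \sum_{b \in \Gamma} q_y(b)^2 ~~\leq~~ \frac{1}{|Y|} \sum_{y \in Y} \max_{b \in \Gamma} q_y(b) ~~\leq~~ \frac{1}{r^2} \ . \]
By the union bound, the probability that some two of these $r$ values coincide is at most $\binom{r}{2} \cdot \frac{1}{r^2} < 1$. Consequently, some outcome satisfies condition~\eqref{eqn:distinct} with $\sigma_j = \ell(x_j)$ for every $j \in [r]$. This outcome defines a clause, all of whose pairs are picked by $\ell$. \qed

\section{From Labelings to Flows} \label{sec:reduction}

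In what follows, we encode a labeling instance as a network with uniform capacities. Throughout this section, $D$ and $U$ are fixed integers with $2 \leq D \leq U$, and $(X, \Sigma, \mathcal{C})$ is an instance given by Lemma~\ref{lem:labeling} with $r = D$. Every arc will have capacity $U$. Commodities will be either \emph{heavy}, with demand $D$, or \emph{light}, with demand $1$.

\subsection{The network} \label{subsec:network}

\paragraph{Tracks.} We start with the source $s$. For each variable $x \in X$, we create a vertex $t_x$, which is the terminal of one heavy commodity. For each pair $p = (x,\sigma) \in X \times \Sigma$, let $C_1, \ldots, C_m$ be the clauses containing $p$, in any order, where possibly $m = 0$. The \emph{track} of $p$ is the path
\[ s ~\to~ h_p ~\to~ u_{p,C_1} ~\to~ w_{p,C_1} ~\to~ u_{p,C_2} ~\to~ w_{p,C_2} ~\to~ \cdots ~\to~ u_{p,C_m} ~\to~ w_{p,C_m} ~\to~ t_x \ , \]
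whose internal vertices are new. In particular, distinct tracks are arc-disjoint. For every clause $C$ containing $p$, we refer to $e_{p,C} = (u_{p,C}, w_{p,C})$ as a \emph{test arc}.

\paragraph{Clause vertices.} For each clause $C \in \mathcal{C}$, we create a vertex $z_C$, which is the terminal of $D(U-1)$ light commodities. For each of the $D$ pairs $p \in C$, we add the \emph{exit arc} $(w_{p,C}, z_C)$.

\paragraph{Valves.} For each clause $C$ and each pair $p \in C$, we create $U$ vertices $v_{p,C,1}, \ldots, v_{p,C,U}$, called \emph{valves}. Each such valve $v$ has one incoming arc, its \emph{inlet} $(s,v)$, and one outgoing arc, its \emph{outlet} $(v, u_{p,C})$. In addition, every valve is the terminal of $U-1$ light commodities. There are no other vertices, arcs, or commodities.

\paragraph{Intuition.} The commodities that terminate at a valve leave one free unit of capacity on its inlet. Together, the $U$ valves in front of a test arc can therefore fill this arc with light flow. On the other hand, a heavy commodity that passes through any one of them raises the load of its inlet to at least $U + D - 1$. Below this load, a heavy commodity has to follow a track from beginning to end, and so it presents the same label to all clauses. Finally, the demand at $z_C$ is chosen so that the $D$ test arcs of $C$ have exactly enough spare capacity for one heavy commodity.

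\subsection{The resulting gap}

\paragraph{Structure.} We first record that the network is small and shallow. The routine verification is given in Appendix~\ref{app:structure}.

\begin{claim} \label{clm:structure}
The network can be constructed in polynomial time. It is acyclic, and each of its directed paths has at most $2B+2$ arcs.
\end{claim}

\paragraph{Completeness.} A labeling that picks at most one pair from each clause can be turned into a routing that respects all capacities, as shown in Section~\ref{subsec:proof_complete}.

\begin{claim} \label{clm:complete}
If $(X, \Sigma, \mathcal{C})$ is a yes-instance, then there is an unsplittable flow in which every arc has load at most $U$.
\end{claim}

\paragraph{Soundness.} In the opposite direction, we prove a statement that also covers partially split flows. For $\theta \in (0,D]$, we say that a fractional flow is \emph{$\theta$-concentrated} when every heavy commodity sends at least $\theta$ units along some single path. No restriction is placed on light commodities. The proof of the next claim appears in Section~\ref{subsec:proof_sound}.

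\begin{claim} \label{clm:sound}
If $(X, \Sigma, \mathcal{C})$ is a no-instance, then every $\theta$-concentrated flow has an arc of load at least $U - 1 + \theta$.
\end{claim}

Every $k$-splittable flow is $\frac{D}{k}$-concentrated. Hence, combining Lemma~\ref{lem:labeling} with Claims~\ref{clm:structure}--\ref{clm:sound} gives the following gap.

\begin{lemma} \label{lem:gap}
Fix integers $2 \leq D \leq U$. Given an acyclic network where all capacities are $U$ and all demands belong to $\{1, D\}$, it is NP-hard to distinguish between the following cases:
\begin{enumerate}
    \item There is an unsplittable flow in which every arc has load at most $U$.
    \item For every $k \geq 1$, every $k$-splittable flow has an arc of load at least $U - 1 + \frac{D}{k}$.
\end{enumerate}
This holds even when the length of every directed path is bounded by a constant that depends only on $D$.
\end{lemma}

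\subsection{Proof of Claim~\ref{clm:complete}} \label{subsec:proof_complete}

\paragraph{The routing.} Let $\ell$ be a labeling that picks at most one pair from every clause. In each clause $C$, we mark one pair $p_C$. This is the pair picked by $\ell$ when there is one, and an arbitrary pair of $C$ otherwise. The commodities are routed as follows:
\begin{itemize}
    \item The heavy commodity of each variable $x$ follows the track of $(x, \ell(x))$.
    \item The $U-1$ light commodities that terminate at a valve use its inlet.
    \item Of the light commodities that terminate at $z_C$, we assign $U-D$ to the pair $p_C$, and $U$ to each other pair of $C$. This accounts for all of them, since $(U-D) + (D-1) \cdot U = D(U-1)$. The $j$-th commodity assigned to $p \in C$ follows the path
    \[ s ~\to~ v_{p,C,j} ~\to~ u_{p,C} ~\to~ w_{p,C} ~\to~ z_C \ . \]
\end{itemize}

\paragraph{The loads.} Each inlet carries the $U-1$ commodities of its valve and at most one other light commodity. Each outlet carries at most one unit, and each exit arc carries at most $U$ units. A track arc that is not a test arc carries at most one heavy commodity and no light ones, so its load is at most $D \leq U$.

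It remains to consider a test arc $e_{p,C}$. The only light commodities on this arc are those of $z_C$ that were assigned to $p$. When $p = p_C$, its load is therefore at most $(U-D) + D = U$. When $p \neq p_C$, the pair $p$ is not picked by $\ell$. Its track then carries no heavy commodity, and the load is exactly $U$. \qed

\subsection{Proof of Claim~\ref{clm:sound}} \label{subsec:proof_sound}

Consider a $\theta$-concentrated flow. For each variable $x$, let $P_x$ be an $s$-$t_x$ path that carries at least $\theta$ units of its heavy commodity. We distinguish between two cases.

\paragraph{Case 1: Some path $P_x$ visits a valve.} The inlet of this valve is its only incoming arc. Thus, the inlet belongs to $P_x$, and it also carries the entire demand of the $U-1$ light commodities that terminate at the valve. Its load is at least $U - 1 + \theta$.

\paragraph{Case 2: No path $P_x$ visits a valve.} We first show that each $P_x$ is a track, by following it backward. Every arc entering $t_x$ is the last arc on the track of some pair $p = (x,\sigma)$. The only arc entering $h_p$ or a vertex $w_{p,C}$ is the one on this track. An arc entering a vertex $u_{p,C}$ either lies on this track or leaves a valve, and the latter option is excluded by the case hypothesis. Hence, $P_x$ coincides with the track of $p$ all the way back to $s$. We set $\ell(x) = \sigma$.

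Since $(X, \Sigma, \mathcal{C})$ is a no-instance, the labeling $\ell$ picks all $D$ pairs of some clause $C$. As a result, each of the $D$ test arcs $\{ e_{p,C} \}_{p \in C}$ lies on one of the paths $P_x$, and it carries at least $\theta$ units of heavy flow.

Now, every arc entering $z_C$ leaves a vertex $w_{p,C}$ with $p \in C$, whose only incoming arc is $e_{p,C}$. Therefore, every $s$-$z_C$ path contains one of these $D$ test arcs. Together, they carry at least $D(U-1)$ units of light flow, so one of them carries at least $U-1$ such units. The load of this arc is at least $U - 1 + \theta$. \qed

\section{Exact Approximation Thresholds} \label{sec:thresholds}

In this section, we translate Lemma~\ref{lem:gap} into approximation lower bounds, and we verify that Theorem~\ref{thm:DGG} matches each of them. We begin with unsplittable flows, where Theorem~\ref{thm:main} follows as a special case, and then allow several paths per commodity.

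\subsection{Unsplittable flows}

For integers $2 \leq D \leq U$, let $\mathcal{I}_{D,U}$ be the class of instances in which every demand belongs to $\{1, \ldots, D\}$ and every capacity is at least $U$.

\begin{theorem} \label{thm:integer}
For all fixed integers $2 \leq D \leq U$, minimum-congestion unsplittable flow on $\mathcal{I}_{D,U}$ can be approximated in polynomial time within factor $1 + \frac{D-1}{U}$. It is NP-hard to approximate within any smaller factor.
\end{theorem}

\paragraph{The lower bound.} The instances of Lemma~\ref{lem:gap} belong to $\mathcal{I}_{D,U}$. In the first case of this lemma, the optimal congestion is $1$. In the second case, taking $k = 1$, it is at least $\frac{U-1+D}{U} = 1 + \frac{D-1}{U}$. An algorithm with any smaller ratio would distinguish between the two cases.

\paragraph{The upper bound.} Because loads are integers, the strict inequality in Theorem~\ref{thm:DGG} saves one unit. This gives the next claim, which is proved in Section~\ref{subsec:proof_upper} and completes the proof of Theorem~\ref{thm:integer}.

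\begin{claim} \label{clm:upper}
Given an instance in $\mathcal{I}_{D,U}$ with optimal congestion $\opt$, one can compute in polynomial time an unsplittable flow of congestion at most $(1 + \frac{D-1}{U}) \cdot \opt$.
\end{claim}

\paragraph{Proof of Theorem~\ref{thm:main}.} Fix an integer $D > \max \{ 1, \frac{1}{\eps} \}$, and let $U = D$. The instances of Lemma~\ref{lem:gap} are then acyclic, they have two demand values, and all their capacities are equal to $d_{\max}$. As shown above, it is NP-hard to decide whether their optimal congestion is $1$ or at least $2 - \frac{1}{D} > 2 - \eps$. \qed

\subsection{Flows with several paths per commodity}

We next consider $k$-splittable flows, which were introduced by \citet{BaierKS05} and studied in the single-source setting by \citet{Kolliopoulos05}. The obvious algorithm cuts every demand into $k$ equal parts and applies Theorem~\ref{thm:DGG}. We show that no polynomial-time algorithm has a better worst-case ratio unless $\mathrm{P} = \mathrm{NP}$, regardless of how it chooses the sizes of these parts.

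\begin{theorem} \label{thm:splittable}
Fix an integer $k \geq 1$ and a number $\rho \in (0,1]$. On instances with $d_{\max} \leq \rho \cdot c_{\min}$, minimum-congestion $k$-splittable flow can be approximated in polynomial time within factor $1 + \frac{\rho}{k}$. For every fixed $\eps > 0$, it is NP-hard to approximate within factor $1 + \frac{\rho}{k} - \eps$.
\end{theorem}
\begin{proof}
For the upper bound, we compute a fractional flow of minimum congestion $\gamma \geq 1$ by linear programming. Clearly, $\gamma$ is a lower bound on the $k$-splittable optimum. We replace each commodity $i$ by $k$ commodities of demand $\frac{d_i}{k}$ with the same terminal, and apply Theorem~\ref{thm:DGG}. The result is a $k$-splittable flow for the original instance, in which every arc $a$ has load at most
\[ \gamma c_a + \frac{d_{\max}}{k} ~~\leq~~ \left( \gamma + \frac{\rho}{k} \right) \cdot c_a ~~\leq~~ \left( 1 + \frac{\rho}{k} \right) \cdot \gamma c_a \ . \]

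For the lower bound, we may assume that $\eps \leq \frac{\rho}{k}$. Fix an integer $U > \frac{2}{\eps}$, and let $D = \lfloor \rho U \rfloor$. Since $\eps \leq \rho \leq 1$, we have $2 \leq D \leq U$, and the instances of Lemma~\ref{lem:gap} satisfy $d_{\max} \leq \rho \cdot c_{\min}$. In the first case of this lemma, the optimal $k$-splittable congestion is $1$. In the second case, it is at least
\[ \frac{U - 1 + D/k}{U} ~~\geq~~ 1 - \frac{1}{U} + \frac{\rho U - 1}{kU} ~~\geq~~ 1 + \frac{\rho}{k} - \frac{2}{U} ~~>~~ 1 + \frac{\rho}{k} - \eps \ . \qedhere \]
\end{proof}

\subsection{Proof of Claim~\ref{clm:upper}} \label{subsec:proof_upper}

In an unsplittable flow, every load is an integer between $0$ and $nD$. Therefore, $\opt$ belongs to the polynomial-size set
\[ \mathcal{R} ~~=~~ \{ 1 \} \cup \left\{ \frac{j}{c_a} ~:~ a \in A, \ j \in [nD], \ j \geq c_a \right\} \ . \]
Using one maximum flow computation per candidate, we find the smallest $\gamma \in \mathcal{R}$ for which there is a fractional flow $f$ with $\load_f(a) \leq \lfloor \gamma c_a \rfloor$ for every $a \in A$. As its loads are integers, an optimal unsplittable flow meets this condition for the candidate $\opt$. It follows that $1 \leq \gamma \leq \opt$.

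Applied to $f$, Theorem~\ref{thm:DGG} returns an unsplittable flow $g$ with $\load_g(a) < \lfloor \gamma c_a \rfloor + D$ for every $a \in A$. Both sides are integers, and hence $\load_g(a) \leq \gamma c_a + D - 1$. Since $c_a \geq U$, we conclude that
\[ \frac{\load_g(a)}{c_a} ~~\leq~~ \gamma + \frac{D-1}{U} ~~\leq~~ \left( 1 + \frac{D-1}{U} \right) \cdot \opt \ , \]
as required. \qed

\section{Concluding Remarks}

We close with two consequences of our reduction and two questions that it leaves open.

\paragraph{Estimating the optimum.} Lemma~\ref{lem:gap} concerns the optimal value, and not only the task of finding a good flow. Unless $\mathrm{P} = \mathrm{NP}$, no efficiently solvable relaxation of the congestion problem has an integrality gap smaller than $2$. In particular, the estimation guarantees of \citet{Svensson12} and \citet{JansenR17} for restricted assignment do not extend to general acyclic networks, even with two demand values.

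\paragraph{Costs and transshipments.} Setting all costs to zero in Theorem~\ref{thm:main} shows that the lower bound of \citet{ErlebachH04} persists no matter how much the cost budget may be exceeded. In addition, one can give each commodity a private terminal, attached to its original terminal by an arc of capacity $U$. Both cases of Lemma~\ref{lem:gap} are unaffected by this change. The resulting instances are unsplittable transshipment instances with one source, so the $2$-approximation of \citet{DebguptaMS26} is optimal as well.

\paragraph{Undirected networks.} Our proof uses arc directions in an essential way. If exit arcs could be traversed backward, a heavy commodity would be able to change tracks through a clause vertex, and Case~2 of Section~\ref{subsec:proof_sound} would fail. We do not know whether a ratio below $2$ is attainable in undirected networks.

\paragraph{Other objectives.} \citet{DinitzGG99} also gave constant-factor approximations for routing all demands in few rounds and for maximizing the routed demand. Valves rely on their light commodities being present together with the heavy ones, which is not guaranteed once commodities may be postponed or rejected. Our construction therefore does not determine the approximation thresholds of these two problems.

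\phantomsection
\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem[Arora et~al.(1998)]{AroraLMSS98}
S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy.
Proof verification and the hardness of approximation problems.
\emph{Journal of the ACM}, 45(3):501--555, 1998.

\bibitem[Arora and Safra(1998)]{AroraS98}
S.~Arora and S.~Safra.
Probabilistic checking of proofs: A new characterization of NP.
\emph{Journal of the ACM}, 45(1):70--122, 1998.

\bibitem[Austrin et~al.(2017)]{AustrinGH17}
P.~Austrin, V.~Guruswami, and J.~H{\aa}stad.
$(2+\eps)$-Sat is NP-hard.
\emph{SIAM Journal on Computing}, 46(5):1554--1573, 2017.

\bibitem[Baier et~al.(2005)]{BaierKS05}
G.~Baier, E.~K\"ohler, and M.~Skutella.
The $k$-splittable flow problem.
\emph{Algorithmica}, 42:231--248, 2005.

\bibitem[Brandts et~al.(2021)]{BrandtsWZ21}
A.~Brandts, M.~Wrochna, and S.~\v{Z}ivn\'y.
The complexity of promise SAT on non-Boolean domains.
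\emph{ACM Transactions on Computation Theory}, 13(4), 2021. arXiv:1911.09065.

\bibitem[Debgupta et~al.(2026)]{DebguptaMS26}
S.~Debgupta, S.~Morell, and M.~Skutella.
Unsplittable transshipments.
arXiv:2602.07230, 2026.

\bibitem[Dinitz et~al.(1999)]{DinitzGG99}
Y.~Dinitz, N.~Garg, and M.~X. Goemans.
On the single-source unsplittable flow problem.
\emph{Combinatorica}, 19(1):17--41, 1999.

\bibitem[Erlebach and Hall(2004)]{ErlebachH04}
T.~Erlebach and A.~Hall.
NP-hardness of broadcast scheduling and inapproximability of single-source unsplittable min-cost flow.
\emph{Journal of Scheduling}, 7(3):223--241, 2004.

\bibitem[Feige(1998)]{Feige98}
U.~Feige.
A threshold of $\ln n$ for approximating set cover.
\emph{Journal of the ACM}, 45(4):634--652, 1998.

\bibitem[Ge et~al.(2026)]{GeXLL26}
J.~Ge, N.~Xie, L.~Li, and J.~Li.
Goemans's unsplittable-flow conjecture: The anatomy of AI-assisted counterexample discovery.
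arXiv:2611.23244, 2026.

\bibitem[Jansen and Rohwedder(2017)]{JansenR17}
K.~Jansen and L.~Rohwedder.
On the configuration-LP of the restricted assignment problem.
In \emph{Proceedings of the 28th ACM-SIAM Symposium on Discrete Algorithms}, 2017.

\bibitem[Kleinberg(1996)]{Kleinberg96}
J.~M. Kleinberg.
Single-source unsplittable flow.
In \emph{Proceedings of the 37th IEEE Symposium on Foundations of Computer Science}, pages 68--77, 1996.

\bibitem[Kolliopoulos(2005)]{Kolliopoulos05}
S.~G. Kolliopoulos.
Minimum-cost single-source 2-splittable flow.
\emph{Information Processing Letters}, 94(1):15--18, 2005.

\bibitem[Kolliopoulos(2007)]{Kolliopoulos07}
S.~G. Kolliopoulos.
Edge-disjoint paths and unsplittable flow.
In \emph{Handbook of Approximation Algorithms and Metaheuristics}. Chapman \& Hall/CRC, 2007.

\bibitem[Kolliopoulos and Stein(2001)]{KolliopoulosS01}
S.~G. Kolliopoulos and C.~Stein.
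Approximation algorithms for single-source unsplittable flow.
\emph{SIAM Journal on Computing}, 31(3):919--946, 2001.

\bibitem[Lenstra et~al.(1990)]{LenstraST90}
J.~K. Lenstra, D.~B. Shmoys, and \'E.~Tardos.
Approximation algorithms for scheduling unrelated parallel machines.
\emph{Mathematical Programming}, 46:259--271, 1990.

\bibitem[Morell and Skutella(2022)]{MorellS22}
S.~Morell and M.~Skutella.
Single source unsplittable flows with arc-wise lower and upper bounds.
\emph{Mathematical Programming}, 192:477--496, 2022.

\bibitem[Raz(1998)]{Raz98}
R.~Raz.
A parallel repetition theorem.
\emph{SIAM Journal on Computing}, 27(3):763--803, 1998.

\bibitem[Shepherd and Vetta(2017)]{ShepherdV17}
F.~B. Shepherd and A.~R. Vetta.
The inapproximability of maximum single-sink unsplittable, priority and confluent flow problems.
\emph{Theory of Computing}, 13(20):1--25, 2017.

\bibitem[Skutella(2002)]{Skutella02}
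M.~Skutella.
Approximating the single source unsplittable min-cost flow problem.
\emph{Mathematical Programming}, 91:493--514, 2002.

\bibitem[Svensson(2012)]{Svensson12}
O.~Svensson.
Santa Claus schedules jobs on unrelated machines.
\emph{SIAM Journal on Computing}, 41(5):1318--1341, 2012.

\bibitem[Swamy et~al.(2025)]{SwamyTVZ25}
C.~Swamy, V.~Traub, L.~Vargas~Koch, and R.~Zenklusen.
Unsplittable cost flows from unweighted error-bounded variants.
arXiv:2510.21287, 2025.

\bibitem[Traub et~al.(2024)]{TraubVZ24}
V.~Traub, L.~Vargas~Koch, and R.~Zenklusen.
Single-source unsplittable flows in planar graphs.
In \emph{Proceedings of the 35th ACM-SIAM Symposium on Discrete Algorithms}, 2024. arXiv:2308.02651.

\end{thebibliography}

\appendix
\section{Additional Proofs}

\subsection{Proof of Claim~\ref{clm:structure}} \label{app:structure}

\paragraph{Size.} There are $|X| \cdot |\Sigma|$ tracks and $D \cdot |\mathcal{C}|$ test arcs. Each test arc comes with one exit arc and $U$ valves. The network thus has $O(|X| \cdot |\Sigma| + DU \cdot |\mathcal{C}|)$ vertices and arcs, along with $O(|X| + DU^2 \cdot |\mathcal{C}|)$ commodities. As $D$ and $U$ are fixed, the construction takes polynomial time.

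\paragraph{Acyclicity and depth.} List $s$ first, then all valves, then the internal vertices of each track in their order along this track, and finally the vertices $\{ t_x \}_{x \in X}$ and $\{ z_C \}_{C \in \mathcal{C}}$. Every arc points forward in this list, so the network is acyclic.

A directed path contains at most one valve, since valves are entered only from $s$. It meets the internal vertices of at most one track, since every arc leaving them ends at some $t_x$ or $z_C$, and these vertices have no outgoing arcs. A track has at most $2B+1$ internal vertices, and a path that enters it through a valve skips its first internal vertex $h_p$. Adding $s$ and one final vertex $t_x$ or $z_C$, every directed path has at most $2B+3$ vertices, and hence at most $2B+2$ arcs. \qed

\end{document}
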